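\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\T{{\mathbb T}^d}
\def\R{{\mathbb R}}
\def\bE{{\mathbf E}}
\def\bP{{\mathbf P}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cQ{{\mathcal Q}}
\def\1{{\mathbf 1}}
\def\d{\,\mathrm{d}}
\def\e{\mathrm{e}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\allowdisplaybreaks

\begin{document}

\title[Global existence and explosion]{Global existence and explosion for superlinear stochastic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

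\begin{abstract}
We study non-negative solutions of $\partial_tu=\frac12\Delta u+b(u)+\sigma(u)\dot W$ on the $d$-dimensional torus, where $b(u)$ grows like $au^\beta$ with $\beta>1$ and $\sigma(u)$ grows like $u^\gamma$. The noise is white in time. In space it is either white ($d=\alpha=1$) or has covariance comparable to $|x|^{-\alpha}$. Put
\[
\gamma_c=1+\frac{2-\alpha}{2d},\qquad \beta_c=1+\frac{4(\gamma-1)}{2-\alpha}.
\]
We prove that the solution is global if $\gamma<\gamma_c$ and $\beta<\beta_c$, and that it explodes with positive probability if $\gamma>\gamma_c$ or $\beta>\beta_c$. For $\beta=\beta_c$ and $\gamma<\gamma_c$ the outcome depends on $a$. For space-time white noise we also treat $\gamma=3/2$, and thereby close the gap between the non-explosion region of Salins and the explosion region of Salins and Zhang. Explosion for $\gamma>\gamma_c$ occurs even when $b=0$, which extends Mueller's blow-up theorem to all dimensions with the optimal exponent.
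\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper has two aims. The first is to determine how strong a multiplicative noise must be in order to stop a superlinear reaction from blowing up. The second is to determine, in every dimension, how strong it must be in order to cause blow-up by itself.

We begin with the model. Let $\T=\R^d/\mathbb Z^d$. We measure distances by $|x|:=(\sum_i\sin^2\pi x_i)^{1/2}$. This chordal metric is equivalent to the flat one and has a smooth square. Let $W$ be a Gaussian noise which is white in time and has spatial covariance $\Lambda$. Thus the martingale $\int_0^t\!\int f_s(y)W(\mathrm ds,\mathrm dy)$ has quadratic variation $\int_0^t\cE(f_s)\d s$, where
\[
\cE(f,g):=\iint f(x)g(y)\Lambda(x-y)\d x\d y,\qquad \cE(f):=\cE(f,f).
\]
We consider the It\^o equation
\begin{equation}\label{eq:spde}
\partial_tu=\tfrac12\Delta u+b(u)+\sigma(u)\dot W,\qquad 0\le u(0)=u_0\in C(\T).
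\end{equation}
The noise is either \emph{white} or \emph{of Riesz type}, which means respectively
\begin{equation}\label{HL}
\begin{aligned}
&d=\alpha=1\ \text{ and }\ \Lambda=\delta_0,\qquad\text{or}\\
&0<\alpha<2\wedge d\ \text{ and }\ c|x|^{-\alpha}\le\Lambda(x)\le C|x|^{-\alpha}.
\end{aligned}\tag{{\bf H}$_\Lambda$}
\end{equation}
The coefficients are locally Lipschitz on $[0,\infty)$, with $b(0)\ge0$ and $\sigma(0)=0$. We extend them to $(-\infty,0)$ by their values at $0$.

\begin{definition}
The \emph{solution} of \eqref{eq:spde} is the unique continuous mild solution obtained by truncating the coefficients. It is defined up to the time $\tau:=\lim_{L\to\infty}\tau_L$, where $\tau_L:=\inf\{t:\|u(t)\|_\infty\ge L\}$. It is \emph{global} if $\tau=\infty$ a.s., and it \emph{explodes} on the event $\{\tau<\infty\}$.
\end{definition}

The solution is a Markov process, and it is non-negative by Lemma \ref{lem:comp}. To describe earlier work, let $b(u)$ grow like $u^\beta$ and $\sigma(u)$ like $u^\gamma$.

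For $b=0$ and white noise the critical exponent is $3/2$. Mueller \cite{Mu91} proved global existence for $\gamma<3/2$. Explosion was proved by Mueller and Sowers \cite{MS} for large $\gamma$, and by Mueller \cite{Mu00} for all $\gamma>3/2$. Salins \cite{Sa1} showed that there is no explosion at $\gamma=3/2$. For colored noise, non-explosion was studied by Franzova \cite{Fr} and Bezdek \cite{Be}, and Salins and Zhang \cite{SZ1} proved it in all dimensions for $\gamma\le1+(2-\alpha)/(2d)$. To our knowledge, no matching explosion theorem was known for colored noise.

Now let $\beta>1$, so that every non-trivial solution of the noiseless equation with $b(u)=u^\beta$ blows up. Additive white noise does not prevent this \cite{BG}. Salins \cite{Sa2} discovered that multiplicative white noise does, provided that
\begin{equation}\label{eq:salins}
(\beta+1)/2<\gamma\le3/2 .
\end{equation}
This condition forces $\beta<2$. In the other direction, Salins and Zhang \cite{SZ2} obtained explosion with positive probability for $\gamma\le\beta/2$, and for $\beta<3$ and $\gamma<(\beta+3)/4$. The region between these results was left open. For a different kind of noise, Chen and Zhang \cite{CZ} recently showed that blow-up can be prevented by a coefficient $\sigma$ chosen according to $b$.

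\subsection{Main results}
Besides \eqref{HL}, we always assume that for some $\gamma\ge0$ and $\kappa\in(0,1]$,
\begin{equation}\label{HS}
\sigma>0\ \text{ on }(0,\infty),\qquad \kappa u^\gamma\le\sigma(u)\le\kappa^{-1}u^\gamma\ \text{ for }u\ge1.\tag{{\bf H}$_\sigma$}
\end{equation}
Set
\[
\gamma_c:=1+\frac{2-\alpha}{2d},\qquad\beta_c:=1+\frac{4(\gamma-1)}{2-\alpha}.
\]
For white noise, $\gamma_c=3/2$ and $\beta_c=4\gamma-3$. When $\gamma=\gamma_c$, the number $\beta_c$ is the Fujita exponent $1+2/d$.

Our first theorem says when the noise prevents blow-up.

\begin{theorem}\label{thm:1}
Suppose that $b(u)\le au^\beta$ for all large $u$, where $a>0$. The solution of \eqref{eq:spde} is global in each of the following cases:
\begin{enumerate}[\rm(i)]
\item $1<\gamma<\gamma_c$ and $\beta<\beta_c$;
\item $1<\gamma<\gamma_c$, $\beta=\beta_c$ and $a\le a_0$, where $a_0=a_0(\Lambda,\sigma)>0$;
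\item the noise is white, $\gamma=3/2$ and $\beta<3$.
\end{enumerate}
\end{theorem}

The second theorem shows that neither exponent can be improved.

\begin{theorem}\label{thm:2}
Let $u_0\not\equiv0$. Then $\bP(\tau<\infty)>0$ in each of the following cases:
\begin{enumerate}[\rm(i)]
\item $\gamma>\gamma_c$ and $b$ is bounded from below, for instance $b=0$;
\item $b(u)\ge au^\beta$ for all large $u$, where $a>0$, $\beta>1$, and either $\beta>\beta_c$, or $\beta=\beta_c$ and $a\ge a_1(\Lambda,\sigma)$;
\item $\gamma=\gamma_c$ and $b(u)\ge au^{1+2/d}$ for all large $u$, where $a>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item For white noise, the two theorems cover every pair $(\beta,\gamma)$ with $\beta>1$. Condition \eqref{eq:salins} is replaced by the optimal condition $(\beta+3)/4<\gamma\le3/2$. For example, the solution of $\partial_tu=\frac12\partial_x^2u+u^2+u^\gamma\dot W$ is global for $5/4<\gamma\le3/2$, and can explode for $1\le\gamma<5/4$ and for $\gamma>3/2$.

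\item Together with \cite{SZ1}, Theorem \ref{thm:2}(i) shows that for $b=0$ explosion is possible if and only if $\gamma>\gamma_c$, in every dimension.

\item For white noise, Theorem \ref{thm:2} is essentially contained in \cite{Mu00,SZ2}, apart from the case $\beta=\beta_c<3$. Our proofs do not rely on those results.

\item Let $1<\gamma<\gamma_c$ and $b(u)=au^{\beta_c}$. By comparison, $\bP(\tau<\infty)$ is non-decreasing in $a$, so there is a critical value of $a$ in $[a_0,a_1]$. We do not compute it. For noise of Riesz type we also leave open the boundary case $\gamma=\gamma_c$, $1<\beta<1+2/d$.
\end{enumerate}
\end{remark}

\subsection{Strategy of the proofs}
A related mechanism appears in the work of Chen, Ren and Zhao \cite{CRZ} on superprocesses in random environments. They control a semilinear SPDE by the parabolic Anderson model $\partial_tv=\frac12\Delta v+v\dot W$. In a weak environment the mass of $v$ persists. In a strong environment the It\^o correction makes $v$ decay exponentially, although its mean is conserved. They also use the fact that the total mass of their semilinear equation is a non-negative supermartingale. Here this dichotomy serves as a heuristic at each height separately, and the mass plays a similar role.

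Near height $M$, equation \eqref{eq:spde} resembles a parabolic Anderson model with coupling $M^{\gamma-1}$. This environment is strong on lengths above $M^{-\theta}$ and weak below, where
\begin{equation}\label{eq:theta}
\theta:=\frac{2(\gamma-1)}{2-\alpha},\qquad\text{so that}\qquad\beta_c=1+2\theta\quad\text{and}\quad\gamma<\gamma_c\iff\theta<1/d .
\end{equation}
The corresponding decay rate is $M^{2\theta}$, and it competes with the reaction rate $aM^{\beta-1}$. This explains $\beta_c$. A bump of height $M$ and width $M^{-\theta}$ has mass $M^{1-d\theta}$, which explains $\gamma_c$.

The total mass alone cannot detect this decay rate. For a flat profile of height $M$, the It\^o correction to the logarithm of the total mass is only $M^{2\gamma-2}$, which leads to \eqref{eq:salins}. Instead, we average $u$ over the length $M^{-\theta}$, truncate it concavely at a height of order $M$, and integrate. In the absence of a reaction this \emph{truncated mass} is a supermartingale for large $M$ (Lemma \ref{lem:key}). A weighted sum of truncated masses, with a correction for colored noise, is a Lyapunov function and yields Theorem \ref{thm:1}. The total mass \emph{minus} such a sum has a positive drift and yields Theorem \ref{thm:2}(i). Under the assumptions of Theorem \ref{thm:2}(ii) the environment is weak on the time scale of the reaction, and we compare with an equation whose drift is linear.

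Several other ingredients are borrowed. Concave functions of local masses are a classical tool for proving extinction of linear systems and strong disorder for polymers; see \cite[Chapter IX]{Li} and \cite{La}. The choice of a scale at each point is a Calder\'on--Zygmund stopping argument. Interpolation against the $L^1$ norm appears in \cite{Kr}. Lemma \ref{lem:crit} adapts the doubling argument of \cite{Mu91,Sa1}.

Section \ref{S:2} collects preliminary estimates, and Section \ref{S:3} introduces the truncated masses. Theorems \ref{thm:1} and \ref{thm:2} are proved in Sections \ref{S:4} and \ref{S:5}. Two standard lemmas are proved in Appendix \ref{S:A}.

The following notation is used throughout.
\begin{itemize}
\item Integrals without a domain are over $\T$, and $B(r):=\{x:|x|\le r\}$.
\item $P_t$ is the semigroup of $\frac12\Delta$ on $\T$. Its kernel satisfies $G_t(x)\le Ct^{-d/2}\e^{-c|x|^2/t}$ for $t\le1$.
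\item For $\gamma>1$ we put $q:=2\gamma-1+\alpha/d$. Then
\begin{equation}\label{eq:q}
q-\beta_c=\alpha(1/d-\theta),\qquad1+2/d-q=2(\gamma_c-\gamma).
\end{equation}
\item The letters $c,C$ denote positive constants which may vary between occurrences. They never depend on the profile $u$ or on the scale index $k$.
\end{itemize}

\section{Some preliminary results}\label{S:2}

\subsection{Estimates for the noise}
Note that $\cE(\cdot)^{1/2}$ is a seminorm, and that $\cE(f,g)$ is increasing in each argument for $f,g\ge0$.

\begin{lemma}\label{lem:E}
Let $f,g,v$ be bounded measurable functions.
\begin{enumerate}[\rm(a)]
\item If $f\ge0$ and a set $Q$ has diameter at most $r$, then $(\int_Qf)^2\le Cr^\alpha\cE(f\1_Q)$.
\item For $t\le1$, $\ \cE(G_t(x-\cdot)f)\le Ct^{-\alpha/2}P_t(f^2)(x)$.
\item If $\gamma>1$ and $g,v\ge0$, then $\cE(gv^\gamma)\le C\|g\|_\infty^{\alpha/d}\big(\int gv\big)^{1-\alpha/d}\int gv^q$.
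\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the lower bound on $\Lambda$, or from the Cauchy--Schwarz inequality for white noise. For (b), use $2|f(y)f(z)|\le f(y)^2+f(z)^2$ and $\|G_t*\Lambda\|_\infty\le Ct^{-\alpha/2}$.

For (c), let $r=2d/(2d-\alpha)\in(1,2]$. By the Hardy--Littlewood--Sobolev inequality, or trivially for white noise,
\[
\cE(gv^\gamma)\le C\|gv^\gamma\|_r^2\le C\|g\|_\infty^{\alpha/d}\Big(\int gv^{\gamma r}\Big)^{2/r}.
\]
Since $\gamma r=(1-r/2)+qr/2$, H\"older's inequality for the measure $g\d y$ gives (c).
\end{proof}

Fix $p>(2d+4)/(2-\alpha)$ and put $e_p:=p(2-\alpha)/4-1-d/2>0$. The next two lemmas are proved in Appendix \ref{S:A}.

\begin{lemma}\label{lem:max}
For every bounded predictable field $\Phi$ and every $T\le1$,
\[
\bE\sup_{t\le T,\,x}\Big|\int_0^t\!\!\int G_{t-s}(x-y)\Phi(s,y)W(\mathrm ds,\mathrm dy)\Big|^p\le CT^{e_p}\,\bE\int_0^T\!\!\int|\Phi|^p\d y\d s .
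\]
\end{lemma}

\begin{lemma}\label{lem:comp}
Let $v$ solve \eqref{eq:spde} with the same $\sigma$ and $W$, with a locally Lipschitz drift $\tilde b\le b$ on $\R$, and with a continuous real initial value $v_0\le u_0$. Then a.s.\ $v\le u$ as long as both solutions exist. In particular $u\ge0$.
\end{lemma}

\subsection{Two reductions}
The first lemma reduces global existence to two integral bounds.

\begin{lemma}\label{lem:crit}
Let $1<\gamma\le\gamma_c$, and let $b(u)\le C(1+u)^\beta$ with $0\le\beta<1+2/d$. Then a.s.\ on $\{\tau<\infty\}$,
\[
\sup_{t<\tau}\int u(t)\d x+\int_0^\tau\!\!\int(1+u)^q\d x\d t=\infty .
\]
\end{lemma}

\begin{proof}
Fix $L$. Let $\zeta$ be the minimum of $\tau$ and the first time $t$ at which $\int u(t)$ or $\int_0^t\!\int(1+u)^q$ is at least $L$. It suffices to show that $u$ is a.s.\ bounded on $[0,\zeta)\times\T$.

Take $M_*\ge\|u_0\|_\infty$ large and put $X_t:=\|u(t)\|_\infty\vee M_*$. Let $\rho_0=0$, and let $\rho_{i+1}$ be the first time after $\rho_i$ at which $X$ equals $2X_{\rho_i}$ or $X_{\rho_i}/2$. Suppose that $\rho_i<\zeta$ and $M:=X_{\rho_i}\ge2M_*$. Choose $T_M=(CL/M)^{2/d}\le1$ so that $\|P_{T_M}u(\rho_i)\|_\infty\le M/8$.

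Write the mild equation from time $\rho_i$ up to time $\rho_{i+1}\wedge\zeta\wedge(\rho_i+T_M)$. The reaction term is at most $CT_MM^\beta\le M/8$, because $\beta<1+2/d$ and $M_*$ is large. Suppose that the stochastic convolution stays below $M/8$. Then $u\le5M/4$ on this time interval, and $u\le3M/8$ at time $\rho_i+T_M$ if that time is reached. In that case $X$ cannot double at a time $\rho_{i+1}<\zeta$.

On the same interval $\sigma(u)^p\le CM^{\gamma p-q}(1+u)^q$. By Lemma \ref{lem:max}, the conditional probability of a doubling at a time $\rho_{i+1}<\zeta$ is therefore at most
\[
C_L\,M^{-p-2e_p/d+\gamma p-q}\;\bE\Big[\int_{\rho_i}^{\rho_{i+1}\wedge\zeta}\!\!\int(1+u)^q\,\Big|\,\cF_{\rho_i}\Big].
\]
By \eqref{eq:q}, the exponent of $M$ equals $-(p-2)(\gamma_c-\gamma)\le0$. Summing over $i$, the expected number of doublings before $\zeta$ from levels at least $2M_*$ is at most $C_LL$. Hence $X$ is a.s.\ bounded on $[0,\zeta)$.
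\end{proof}

The second lemma reduces explosion to the case of large initial values.

\begin{lemma}\label{lem:reach}
Suppose that $u_0(0)>0$. There is $r_0>0$ such that for every $L>0$ there is $t_1>0$ with
\[
\bP\big(\tau\le t_1,\ \text{ or }\ \tau>t_1\text{ and }u(t_1)\ge L\text{ on }B(r_0)\big)>0 .
\]
\end{lemma}

\begin{proof}
Let $m=u_0(0)/4$ and choose $r_0$ with $u_0\ge3m$ on $B(r_0)$. Choose $T>0$ with $m\e^T\ge L+1$, and put $L'=m+\e^T\|u_0\|_\infty+1$. Let $\lambda$ be large and $t_1=T/\lambda$, so that $P_{t_1}u_0\ge2m$ on $B(r_0)$. Since $\lambda$ is large and $\sigma$ is bounded away from zero on $[m/2,L']$, there is $h>0$ with
\[
b(z)+h\sigma(z)\ge\lambda(z-m)\qquad\text{for all }z\le L'.
\]
The function $\Lambda*1$ is a positive constant. So by Girsanov's theorem, on $[0,t_1]$ there is an equivalent measure under which $u$ solves \eqref{eq:spde} with drift $b+h\sigma$ and a noise $\widetilde W$ distributed as $W$.

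Under this measure, let $v$ solve the equation with initial value $u_0$ and drift $\min\{\lambda(z-m),\,b(z)+h\sigma(z)\}$. Put
\[
Z(t,x)=\int_0^t\!\!\int\e^{\lambda(t-s)}G_{t-s}(x-y)\sigma(v(s,y))\widetilde W(\mathrm ds,\mathrm dy).
\]
For $t\le t_1$, and until $\|Z\|_\infty$ reaches $1$, we have $v(t)=m+\e^{\lambda t}(P_tu_0-m)+Z(t)<L'$. By Lemma \ref{lem:max}, $\|Z\|_\infty$ reaches $1$ by time $t_1$ with probability at most $Ct_1^{e_p+1}$, where $C$ does not depend on $\lambda$ or $h$. This is less than $1$ for large $\lambda$. On the complementary event $v(t_1)\ge L$ on $B(r_0)$, and Lemma \ref{lem:comp} applies.
\end{proof}

\section{Drift estimates for truncated masses}\label{S:3}

In this section $\gamma>1$, and only the lower bound in \eqref{HS} is used. The letter $u$ denotes an arbitrary non-negative continuous function on $\T$.

\subsection{The critical scale of a point}
Let $K\ge1$ be a constant to be fixed in Lemma \ref{lem:key}, and let $n:=2d+\alpha/(\gamma-1)$. For integers $k\ge0$ put
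\begin{gather*}
\ell_k:=2^{-k},\qquad M_k:=K\ell_k^{-1/\theta},\qquad m_k:=M_k\ell_k^d,\\
\<x\>_k:=(1+|x|^2/\ell_k^2)^{1/2},\qquad\phi_k(x):=\ell_k^{-d}\<x\>_k^{-n}.
\end{gather*}
Then
\begin{equation}\label{eq:scale}
M_k^{2\gamma-2}\ell_k^{-\alpha}=K^{2\gamma-2}\ell_k^{-2},\qquad M_k^{\beta_c}=K^{2\theta}M_k\ell_k^{-2}.
\end{equation}
The sequence $m_k$ is geometric. It increases if $\gamma<\gamma_c$ and decreases if $\gamma>\gamma_c$. We have $\int\phi_k\ge c$, and $\int\phi_k\<\cdot\>_k^r\le C_r$ for $r<n-d$. We shall often use the inequality $\<x+y\>_k\le\sqrt2\,\<x\>_k\<y\>_k$.

Let $u_*:=M_0/\int\phi_0\ge K$, and define
\[
N:=\int(u+u_*),\qquad A_k:=M_k^{-1}\phi_k*(u+u_*).
\]
The following bounds are inherited from the kernels, with constants independent of $K$:
\begin{gather}
\ell_k|\nabla A_k|+\ell_k^2|\Delta A_k|\le CA_k,\qquad A_k(y)\le C\<x-y\>_k^nA_k(x),\label{eq:A1}\\
2^{-n}m_kA_k\le m_{k+1}A_{k+1}\le m_kA_k\le N.\label{eq:A2}
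\end{gather}
We have $A_0\ge1$ by the choice of $u_*$, and $A_k\to0$ uniformly. Hence the sets
\[
U_k:=\{y:\ A_k(y)\ge1\ \text{ and }\ A_j(y)<1\text{ for all }j>k\}
\]
form a finite partition of $\T$. By \eqref{eq:A2}, $1\le A_k\le2^{n+1/\theta}$ on $U_k$. So by \eqref{eq:A1} there is $R\ge1$, independent of $K$, such that
\begin{equation}\label{eq:zone}
A_k(x)\in[1/R,R]\qquad\text{whenever }\operatorname{dist}(x,U_k)\le\pi\sqrt d\,\ell_k .
\end{equation}

\subsection{The drift of a truncated mass}
Fix $\psi\in C^2([0,\infty))$ with
\[
\psi(0)=0,\qquad\psi'(3R)=0,\qquad\1_{[1/(2R),2R]}\le-\psi''\le\1_{[1/(3R),3R]} .
\]
Thus $\psi$ is concave and non-decreasing, linear near $0$, and constant on $[3R,\infty)$. Moreover $\psi'\ge c$ on $[0,2R]$. The truncated mass at scale $k$ is
\[
\Psi_k:=M_k\int\psi(A_k(x))\d x .
\]

For a functional $F$ we denote by $DF(y)$ its derivative with respect to $u(y)$. For $t<\tau$ we write It\^o's formula as
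\[
\mathrm dF(u(t))=\cL F\d t+\int DF(y)\sigma(u(t,y))W(\mathrm dt,\mathrm dy),\qquad\cL F=\cL_0F+\int DF(y)b(u(y))\d y .
\]
Here $\cL_0F$ collects the Laplacian term and the It\^o correction. In particular $\cL_0N=0$. For fixed $x$, the process $A_k(x)$ is a real semimartingale with $\cL_0A_k(x)=\frac12\Delta A_k(x)$, and its quadratic variation grows at the rate
\[
\Gamma_k(x):=M_k^{-2}\,\cE\big(\phi_k(x-\cdot)\sigma(u)\big).
\]
The one-dimensional It\^o formula, the stochastic Fubini theorem and an integration by parts give
\begin{equation}\label{eq:ito}
\cL_0\Psi_k=\frac{M_k}2\int\psi''(A_k)\big(\Gamma_k-|\nabla A_k|^2\big)\d x,\qquad D\Psi_k(y)=\int\psi'(A_k(x))\phi_k(x-y)\d x .
\end{equation}
Note that $0\le\Psi_k\le CN$ and $0\le D\Psi_k\le C$.

We shall use series $\sum_kw_k\Psi_k$ with summable weights. Before time $\tau_L$ we have $A_k<1/(3R)$ for all large $k$, and for these $k$ the functional $\Psi_k$ is a constant multiple of $N$. It\^o's formula therefore applies to such series term by term.

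\begin{lemma}\label{lem:key}
One can choose $K$ and an integer $k_0$ such that, for all $u$ and $k$,
\[
\cL_0\Psi_k\le-\tfrac14S_k+C\1_{\{k<k_0\}},\qquad\text{where}\quad S_k:=M_k\int_{\{1/(2R)\le A_k\le2R\}}\big(\Gamma_k+\ell_k^{-2}\big)\d x .
\]
\end{lemma}

\begin{proof}
Fix $x$ and let $f=\phi_k(x-\cdot)\sigma(u)$. By Lemma \ref{lem:E}(a), the integral of $f$ over $x+B(2^j\ell_k)$ is at most $C(2^j\ell_k)^{\alpha/2}\cE(f)^{1/2}$. Multiplying by $2^{-j\alpha}$ and summing over $j\ge0$ gives
\[
\int f(y)\<x-y\>_k^{-\alpha}\d y\le C\ell_k^{\alpha/2}\cE(f)^{1/2}.
\]
We have $\kappa(u-1)_+^\gamma\le\sigma(u)$ and $\int\phi_k\<\cdot\>_k^{\alpha/(\gamma-1)}\le C$. H\"older's inequality therefore yields
\[
\big(\phi_k*(u-1)_+(x)\big)^\gamma\le C\ell_k^{\alpha/2}\cE(f)^{1/2},
\]
with $C$ independent of $K$.

Suppose that $A_k(x)\in[1/(3R),3R]$. If $k\ge k_0(K)$, then
\[
\phi_k*(u-1)_+(x)\ge M_kA_k(x)-C(1+u_*)\ge M_k/(6R).
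\]
By \eqref{eq:scale} it follows that $\Gamma_k(x)\ge c_1K^{2\gamma-2}\ell_k^{-2}$. By \eqref{eq:A1}, $|\nabla A_k(x)|^2\le C_1\ell_k^{-2}$. Neither $c_1$ nor $C_1$ depends on $K$, so we may fix $K$ with $c_1K^{2\gamma-2}\ge2C_1+1$. For $k\ge k_0$ we then have
\[
\Gamma_k-|\nabla A_k|^2\ge\tfrac12(\Gamma_k+\ell_k^{-2})\qquad\text{wherever }\psi''(A_k)\ne0,
\]
and the claim follows from \eqref{eq:ito}. For the finitely many $k<k_0$, the terms containing $|\nabla A_k|^2$ and $\ell_k^{-2}$ are bounded by a constant.
\end{proof}

From now on $K$ is fixed, and constants may depend on it.

\section{Global existence in ``strong'' environments}\label{S:4}

In this section $1<\gamma<\gamma_c$, except at the very end.

\subsection{A dissipation estimate at one scale}
On $U_k$, the reaction will be compared with
\[
Y_k:=M_k\ell_k^{-2}\int_{U_k}(1+u/M_k)^q\d y .
\]

\begin{lemma}\label{lem:Fk}
There are functionals $F_k\ge\Psi_k$, equal to $\Psi_k$ when $\sup A_k<1/(3R)$, such that
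\[
\cL_0F_k\le-cY_k+C\1_{\{k<k_0\}},\qquad0\le DF_k(y)\le C\int_{\{A_k\le3R\}}\phi_k(x-y)\d x .
\]
For white noise this requires only the lower bound in \eqref{HS}.
\end{lemma}

\begin{proof}
We write $\ell=\ell_k$, $M=M_k$ and $v=1+u/M$.

\emph{Step 1: white noise.} Here $q=2\gamma$, and we take $F_k=\Psi_k$. We have $\Gamma_k(x)\ge cM^{-2}\ell^{-2}\int_{x+B(\ell)}\sigma(u)^2$. By \eqref{eq:zone}, Fubini's theorem and \eqref{eq:scale},
\[
S_k\ge c\int_{U_k}\big(M^{-1}\ell^{-1}\sigma(u)^2+M\ell^{-2}\big)\d y\ge cY_k .
\]
So Lemma \ref{lem:key} gives the result.

\emph{Step 2: a corrector for noise of Riesz type.} In this case $S_k$ does not control $\int_{U_k}u^q$, and we use the smoothing of the heat flow. By \eqref{eq:q},
\[
\eta:=1-d(q-1)/2=1-\alpha/2-d(\gamma-1)>0 .
\]
Let $n_1:=4n(\gamma-1)/\eta$ and $n_2:=q(n+n_1d/2)+d+1$. Fix $x$, and put $\omega(z):=\<z-x\>_k$ and $s(z):=\eps\ell^2\omega(z)^{-n_1}$, where $\eps\in(0,1)$ is chosen below. Define
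\[
J(x):=\ell^{-d-2}\int\omega(z)^{-n_2}\int_0^{s(z)}\big(P_sv(z)\big)^q\d s\d z .
\]
For $s>0$, the process $P_sv(z)\ge1$ is a real semimartingale with $\cL_0P_sv(z)=\partial_sP_sv(z)$. Apply It\^o's formula to its $q$th power, integrate over $s\in[s_0,s(z)]$ and over $z$, and let $s_0\downarrow0$. The limit is justified before $\tau_L$ by the continuity of $u$, Lemma \ref{lem:E}(b) and $\alpha<2$. We obtain
\[
DJ(x)(y)=qM^{-1}\ell^{-d-2}\int\omega(z)^{-n_2}\int_0^{s(z)}(P_sv(z))^{q-1}G_s(z-y)\d s\d z
\]
and $\cL_0J(x)=I_1-I_2+I_3$, where
\begin{gather*}
I_1=\ell^{-d-2}\int\omega(z)^{-n_2}\big(P_{s(z)}v(z)\big)^q\d z,\qquad I_2=\ell^{-d-2}\int\omega^{-n_2}v^q,\\
I_3=\frac{q(q-1)}{2M^2\ell^{d+2}}\int\omega(z)^{-n_2}\int_0^{s(z)}(P_sv(z))^{q-2}\,\cE\big(G_s(z-\cdot)\sigma(u)\big)\d s\d z .
\end{gather*}

\emph{Step 3: bounds for the corrector.} We claim that if $A_k(x)\le3R$, then
\begin{equation}\label{eq:J}
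0\le J(x)\le C,\qquad0\le DJ(x)(y)\le CM^{-1}\phi_k(x-y),\qquad\cL_0J(x)\le C\ell^{-2}-\tfrac12I_2 .
\end{equation}
Let $s\le\ell^2$. The Gaussian bound gives
\[
G_s(z-y)\le Cs^{-d/2}\<z-y\>_k^{-n}\le C(\ell^2/s)^{d/2}\omega(z)^n\phi_k(x-y),
\]
and also $\int G_s\<\cdot\>_k^r\le C_r$ for every $r\ge0$. Since $\phi_k*v(x)\le C$, it follows that
\begin{equation}\label{eq:Ps}
P_sv\le C(\ell^2/s)^{d/2}\omega^n,\qquad P_s(\omega^{-r})\le C_r\,\omega^{-r}.
\end{equation}
As $n_2\ge nq$, these bounds yield
\[
DJ(x)(y)\le CM^{-1}\ell^{-d-2}\int_0^{\ell^2}(\ell^2/s)^{1-\eta}P_s(\omega^{-n})(y)\d s\le CM^{-1}\phi_k(x-y).
\]
Hence also $qJ(x)=M\int v(y)DJ(x)(y)\d y\le C$.

Next, $\sigma(u)\le CM^\gamma v^\gamma$. By Lemma \ref{lem:E}(c), \eqref{eq:scale} and \eqref{eq:Ps}, for $s\le s(z)$,
\begin{align*}
M^{-2}(P_sv(z))^{q-2}\cE\big(G_s(z-\cdot)\sigma(u)\big)
&\le CM^{2\gamma-2}s^{-\alpha/2}(P_sv(z))^{2\gamma-2}P_s(v^q)(z)\\
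&\le C\ell^{-2}(\ell^2/s)^{1-\eta}\omega(z)^{2n(\gamma-1)}P_s(v^q)(z)\\
&\le C\eps^{\eta/2}\ell^{-2}(\ell^2/s)^{1-\eta/2}P_s(v^q)(z).
\end{align*}
The last line uses the choice of $n_1$. Extend the $s$-integral in $I_3$ to $[0,\ell^2]$, and move $P_s$ onto $\omega^{-n_2}$ by symmetry. Then \eqref{eq:Ps} gives $I_3\le C\eps^{\eta/2}I_2$, with $C$ independent of $\eps$. Fix $\eps$ so that $I_3\le I_2/2$. Finally, by \eqref{eq:Ps} and the choice of $n_2$,
\[
I_1\le C\ell^{-d-2}\int\omega^{-d-1}\le C\ell^{-2}.
\]
This proves \eqref{eq:J}.

\emph{Step 4: conclusion.} Fix $\chi\in C^2$ with $\1_{[1/R,R]}\le\chi\le\1_{[1/(2R),2R]}$, and put
\[
\Theta_k:=M\int\chi(A_k(x))J(x)\d x .
\]
By the product rule, at each point $x$,
\begin{align*}
\cL_0\big(\chi(A_k)J\big)={}&\chi(A_k)\cL_0J+\tfrac12J\big(\chi'(A_k)\Delta A_k+\chi''(A_k)\Gamma_k\big)\\
&+\chi'(A_k)\,\cE\big(M^{-1}\phi_k(x-\cdot)\sigma(u),\ \sigma(u)DJ\big).
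\end{align*}
By \eqref{eq:J}, the last term is at most $C|\chi'(A_k)|\Gamma_k$. Using \eqref{eq:A1}, \eqref{eq:J} and then \eqref{eq:zone}, we get
\[
\cL_0\Theta_k\le CS_k-cM\ell^{-d-2}\int\chi(A_k(x))\int_{x+B(\ell)}v^q\d y\d x\le CS_k-cY_k .
\]
Let $F_k:=\Psi_k+\delta\Theta_k$ with $\delta>0$ small and independent of $k$. The bound on $\cL_0F_k$ follows from Lemma \ref{lem:key}. Moreover,
\[
DF_k(y)=\int\Big[\big(\psi'(A_k)+\delta\chi'(A_k)J\big)(x)\,\phi_k(x-y)+\delta M\chi(A_k(x))\,DJ(x)(y)\Big]\d x .
\]
This is non-negative for small $\delta$, because $\psi'\ge c$ on $[0,2R]$. The upper bound follows from \eqref{eq:J}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
We now sum over the scales.

\begin{proposition}\label{prop:mass}
There is $a_0>0$ with the following property. If $b(u)\le a_0u^{\beta_c}$ for all large $u$, then for every $t_0<\infty$, a.s.
\[
\sup_{t<t_0\wedge\tau}\int u(t)\d x+\int_0^{t_0\wedge\tau}\!\!\int(1+u)^q\d x\d t<\infty .
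\]
For white noise this requires only the lower bound in \eqref{HS}.
\end{proposition}

\begin{proof}
Recall that $m_k$ increases geometrically. Let $w_k:=m_k^{-1/4}$ and $F:=\sum_kw_kF_k$.

We first show that
\begin{equation}\label{eq:DF}
0\le DF(y)\le Cw_k\qquad\text{for }y\in U_k .
\end{equation}
The terms with $j\ge k$ contribute at most $C\sum_{j\ge k}w_j\le Cw_k$. Let $j<k$. By \eqref{eq:A2}, $A_j(y)\ge m_k/m_j$. By \eqref{eq:A1}, the inequality $A_j(x)\le3R$ then forces $\<x-y\>_j^n\ge c\,m_k/m_j$. Since $n>2d$, Lemma \ref{lem:Fk} gives
\[
DF_j(y)\le C(m_j/m_k)^{1/2}\int\phi_j\<\cdot\>_j^{n/2}\le C(m_j/m_k)^{1/2}.
\]
As $\sum_{j<k}w_j(m_j/m_k)^{1/2}\le Cw_k$, this proves \eqref{eq:DF}.

We have $\beta_c\le q$ by \eqref{eq:q}. So by \eqref{eq:scale}, for all $u\ge0$ and all $k$,
\[
b(u)\le C_b+a_0K^{2\theta}M_k\ell_k^{-2}(1+u/M_k)^q .
\]
Together with \eqref{eq:DF}, this gives $\int DF\,b(u)\le CC_b+Ca_0\sum_kw_kY_k$, where $C$ does not depend on $b$. For $a_0$ small, Lemma \ref{lem:Fk} now yields
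\[
\cL F\le C'-c\sum_kw_kY_k .
\]
Since $F\ge0$, stopping at $\tau_L$ and letting $L\to\infty$ gives, for every $H>0$,
\[
\bP\Big(\sup_{t<t_0\wedge\tau}F(u(t))>H\Big)\le\frac{F(u_0)+C't_0}{H},\qquad\bE\int_0^{t_0\wedge\tau}\sum_kw_kY_k\d t<\infty .
\]

Let $k$ be the least index with $m_k\ge N$. Then $m_k\le CN$, because $N\ge m_0$, and $A_k\le1$ by \eqref{eq:A2}. Hence
\[
F\ge w_k\Psi_k\ge cw_kM_k\int A_k\ge cN^{3/4}.
\]
Thus $N$ is a.s.\ bounded on $[0,t_0\wedge\tau)$. By \eqref{eq:A2}, $U_k$ is empty when $m_k>N$. So only finitely many indices $k$ occur along a given path, and $\sum_kw_kY_k$ is at least a positive random constant times $\int(1+u)^q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
In cases (i) and (ii) we have $b(u)\le a_0u^{\beta_c}$ for large $u$, and $\beta_c<1+2/d$. The result follows from Proposition \ref{prop:mass} and Lemma \ref{lem:crit}.

In case (iii), choose $\gamma'\in(1,3/2)$ with $\beta<4\gamma'-3$. The lower bound in \eqref{HS} holds with $\gamma'$ in place of $\gamma$, so Proposition \ref{prop:mass} applies with $\gamma'$. It shows that $\int u(t)$ is bounded on $[0,t_0\wedge\tau)$. Since $\beta<2\gamma'$, it also shows that $\int_0^{t_0\wedge\tau}\!\int b(u)_+<\infty$. Hence the continuous local martingale
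\[
\int_0^t\!\!\int\sigma(u)W(\mathrm ds,\mathrm dx)=\int u(t)-\int u_0-\int_0^t\!\!\int b(u)
\]
is a.s.\ bounded from below on $[0,t_0\wedge\tau)$. Being a time-changed Brownian motion, it has finite quadratic variation there. This means that $\int_0^{t_0\wedge\tau}\!\int(1+u)^3<\infty$. Lemma \ref{lem:crit}, with $\gamma=3/2$ and $q=3$, completes the proof.
\end{proof}

\section{Explosion}\label{S:5}

After a translation we may assume that $u_0(0)>0$.

\subsection{Explosion caused by the noise}
In this subsection $\gamma>1$, and we use the notation of Section \ref{S:3}. We first show that the dissipations $S_k$ control the quadratic variation of the total mass.

\begin{lemma}\label{lem:QV}
For all $u$ and $k$, $\ \cE(\sigma(u)\1_{U_k})\le CN^{1-\alpha/d}m_k^{\alpha/d}S_k$.
\end{lemma}

\begin{proof}
Let $\cQ$ be the family of dyadic cubes of side $\ell_k$ which meet $U_k$. By \eqref{eq:zone}, $A_k\in[1/R,R]$ on each of them. Since $\int A_k\le CN/M_k$, we have
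\[
\#\cQ\le CN/m_k .
\]
Put $e_Q:=\cE(\sigma(u)\1_Q)^{1/2}$. For $x\in Q$ we have $\phi_k(x-\cdot)\ge c\ell_k^{-d}\1_Q$, and so $\Gamma_k(x)\ge cm_k^{-2}e_Q^2$. Therefore
\[
\sum_{Q\in\cQ}e_Q^2\le Cm_kS_k .
\]
For white noise this already proves the lemma.

For noise of Riesz type,
\[
\cE\big(\sigma(u)\1_Q,\sigma(u)\1_{Q'}\big)\le C\big(1+\operatorname{dist}(Q,Q')/\ell_k\big)^{-\alpha}e_Qe_{Q'} .
\]
Indeed, if the distance is at most $\ell_k$, this follows from the Cauchy--Schwarz inequality. Otherwise it follows from the upper bound on $\Lambda$ and Lemma \ref{lem:E}(a). For fixed $Q$, the $i$th nearest cube $Q'$ satisfies $1+\operatorname{dist}(Q,Q')/\ell_k\ge ci^{1/d}$. Since $\alpha<d$, the sum of the above coefficients over $Q'\in\cQ$ is at most $C(\#\cQ)^{1-\alpha/d}$. Using $2e_Qe_{Q'}\le e_Q^2+e_{Q'}^2$, we conclude that
\[
\cE(\sigma(u)\1_{U_k})\le C(\#\cQ)^{1-\alpha/d}\sum_{Q\in\cQ}e_Q^2\le C(N/m_k)^{1-\alpha/d}m_kS_k.\qedhere
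\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}(i) and (iii)]
In both cases we construct a functional $\Xi$ such that
\begin{equation}\label{eq:Xi}
N/2\le\Xi\le N,\qquad0\le D\Xi\le1,\qquad\cL\Xi\ge cN^{\alpha/d-1}\cE(\sigma(u))-C .
\end{equation}

In case (i), $m_k$ decreases geometrically, so the weights $w_k:=m_k^{\alpha/(2d)}$ are summable. By the triangle inequality, the Cauchy--Schwarz inequality and Lemma \ref{lem:QV},
\[
\cE(\sigma(u))\le\Big(\sum_kw_k\Big)\sum_kw_k^{-1}\cE(\sigma(u)\1_{U_k})\le CN^{1-\alpha/d}\sum_kw_kS_k .
\]
Let $\Xi:=N-\delta\sum_kw_k\Psi_k$. The first two properties in \eqref{eq:Xi} hold for small $\delta>0$. The third follows from Lemma \ref{lem:key}, since $b$ is bounded from below.

In case (iii) we have $q=1+2/d$, and we take $\Xi=N$. Then $\cL\Xi=\int b(u)\ge c\int(1+u)^q-C$. Lemma \ref{lem:E}(c), with $g=1$ and $v=1+u$, gives \eqref{eq:Xi}.

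Now let $V:=\Xi^{2-2\gamma}$. The quadratic variation of $\Xi$ grows at a rate at most $\cE(\sigma(u))$. By Lemma \ref{lem:E}(a) and Jensen's inequality, $\cE(\sigma(u))\ge cN^{2\gamma}$ for large $N$. Hence there is $L_0$ such that, whenever $\Xi\ge L_0$,
\[
\cL V\le-(2\gamma-2)\,\Xi^{1-2\gamma}\Big(\cL\Xi-\frac{2\gamma-1}{2\,\Xi}\,\cE(\sigma(u))\Big)\le-cN^{\alpha/d}\le-1 .
\]
Suppose that $\Xi(u_0)>L_0$. Let $\zeta$ be the first time before $\tau$ at which $\Xi=L_0$, with $\zeta=\infty$ if there is none. For all $t$ and $L$,
\[
\bE\,V(u(t\wedge\zeta\wedge\tau_L))+\bE[t\wedge\zeta\wedge\tau_L]\le V(u_0).
\]
It follows that $\zeta\wedge\tau<\infty$ a.s., and that $\bP(\zeta<\tau)\le(L_0/\Xi(u_0))^{2\gamma-2}<1$. Thus $\bP(\tau<\infty)>0$ whenever $\int u_0>2L_0$. The general case follows from Lemma \ref{lem:reach} and the Markov property.
\end{proof}

\subsection{Explosion in ``weak'' environments}
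Blow-up proofs by branching over successive heights go back to \cite{MS,Mu00}. For colored noise, disjoint regions of space are not independent, so we branch in time instead.

\begin{proof}[Proof of Theorem \ref{thm:2}(ii)]
For large $M$ put $\lambda=aM^{\beta-1}$ and $r=\lambda^{-1/2}$. Then
\[
b(z)\ge\lambda(z-M)\qquad\text{for all }z\in\R .
\]
Let $f$ be continuous with $\1_{B(r/2)}\le f\le\1_{B(r)}$. There is $c_0=c_0(d)$ such that $P_tf\ge c_0T^{-d/2}$ on $B(r)$ whenever $T\ge1$ and $T\le\lambda t\le2T$. Put $\varrho=4^{1/(\beta-1)}$ and $H=3T^{d/2}/c_0$, and fix $T$ so large that $\e^T\ge\varrho H$. We take $M$ so large that $2T/\lambda\le1$.

\emph{Step 1: one trial.} Consider a time interval $I=[t_0,t_0+2T/\lambda]$. Let $v$ solve
\[
\partial_tv=\tfrac12\Delta v+\lambda(v-M)+\sigma(v)\dot W\quad\text{on }I,\qquad v(t_0)=M(Hf-1).
\]
Then
\[
v(t_0+t)=M+M\e^{\lambda t}(HP_tf-2)+Z(t),
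\]
where $Z$ is the stochastic convolution of $\sigma(v)$ with the kernel $\e^{\lambda t}G_t$. Say that $I$ is \emph{good at height $M$} if $\|Z(t)\|_\infty<M/2$ for all $t\le2T/\lambda$. This event depends only on the noise during $I$.

Until $\|Z\|_\infty$ reaches $M/2$, we have $|v|\le CM$, and $v\le0$ wherever $HP_tf\le1/2$. So during this time $\sigma(v)$ is bounded by $CM^\gamma$ and vanishes outside $B(Cr)$. Lemma \ref{lem:max} gives
\[
\bP(I\text{ is not good})\le CM^{-p}\lambda^{-e_p-1}r^dM^{\gamma p}=C\big(a^{-1}M^{\beta_c-\beta}\big)^{p(2-\alpha)/4},
\]
with $C$ independent of $a$ and $M$. Under the assumptions of (ii), with $a_1$ large enough, this probability is at most $1/4$ for all large $M$.

Suppose that $I$ is good, that $I\subset[0,\tau)$, and that $u(t_0)\ge HM$ on $B(r)$. Then $u(t_0)\ge v(t_0)$ on $\T$. By Lemma \ref{lem:comp},
\begin{equation}\label{eq:step}
u\ge v\ge M\e^T\ge H\varrho M\quad\text{on }B(r),\text{ throughout the second half of }I .
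\end{equation}

\emph{Step 2: a binary tree of trials.} Replacing $M$ by $\varrho M$ multiplies $\lambda$ by $4$. Take $[0,2T/\lambda]$ as the root, and let the two children of an interval be its last two quarters. Test the intervals of generation $j$ at height $\varrho^jM$.

Let $\pi_{j,i}$ be the probability that a given interval of generation $j$ does not start a descending chain of $i$ good intervals. The subtrees of its two children use the noise on time intervals with disjoint interiors, and so are independent. Therefore
\[
\pi_{j,0}=0,\qquad\pi_{j,i+1}\le\tfrac14+\pi_{j+1,i}^2 .
\]
No independence between an interval and its children is needed here. By induction, $\pi_{j,i}\le1/2$ for all $i$ and $j$. So with probability at least $1/2$ the root starts good chains of every length.

Suppose that $u_0\ge HM$ on $B(r)$. On the event just described, $\tau>2T/\lambda$ is impossible, since iterating \eqref{eq:step} would make $u$ unbounded on $[0,2T/\lambda]\times\T$. Hence $\bP(\tau<\infty)\ge1/2$. For general $u_0$, take $M$ so large that $r\le r_0$, and apply Lemma \ref{lem:reach} with $L=HM$ and the Markov property.
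\end{proof}

\appendix
\section{Maximal inequality and comparison principle}\label{S:A}

Both results are of a standard type. We include proofs because we need them on the torus under \eqref{HL}.

\begin{proof}[Proof of Lemma \ref{lem:max}]
We use the factorization method \cite[Section 5.3]{DZ}. Choose $\nu$ with $(d+2)/(2p)<\nu<(2-\alpha)/4$. Let $Z$ be the stochastic convolution in the statement, and let $Z_\nu$ be the same integral with the extra factor $(t-s)^{-\nu}$. By the Burkholder--Davis--Gundy inequality, Lemma \ref{lem:E}(b) and Young's inequality,
\begin{align*}
\bE\int_0^T\|Z_\nu(t)\|_p^p\d t&\le C\,\bE\int_0^T\Big\|\int_0^t(t-s)^{-2\nu-\alpha/2}P_{t-s}\big(\Phi(s)^2\big)\d s\Big\|_{p/2}^{p/2}\d t\\
&\le CT^{p(2-\alpha)/4-\nu p}\,\bE\int_0^T\!\!\int|\Phi|^p .
\end{align*}
We have $Z(t)=\frac{\sin\pi\nu}\pi\int_0^t(t-s)^{\nu-1}P_{t-s}Z_\nu(s)\d s$ and $\|P_tg\|_\infty\le Ct^{-d/(2p)}\|g\|_p$. H\"older's inequality then gives
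\[
\sup_{t\le T}\|Z(t)\|_\infty^p\le CT^{\nu p-1-d/2}\int_0^T\|Z_\nu(t)\|_p^p\d t .
\]
The two estimates together prove the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:comp}]
By truncation we may assume that the coefficients are bounded and Lipschitz, and by iteration that $t\le1$. As in \cite{CH}, we mollify the noise. Let $W^\delta$ be the spatial convolution of $W$ with $G_\delta$, and let $u^\delta,v^\delta$ be the corresponding solutions. The covariance $\Lambda*G_{2\delta}$ is smooth. For such a noise, It\^o's formula for $\int(v^\delta-u^\delta)_+^2$ and Gronwall's lemma give $v^\delta\le u^\delta$; see \cite[Theorem 2.26]{Pa} and \cite[Appendix B]{CRZ}.

Lemma \ref{lem:E}(b) holds for $\Lambda*G_{2\delta}$ with the same constant. Hence the function $g_\delta(t):=\sup_x\bE|u(t,x)-u^\delta(t,x)|^2$ satisfies
\[
g_\delta(t)\le C\int_0^t(t-s)^{-\alpha/2}g_\delta(s)\d s+C\sup_{[0,1]\times\T}r_\delta,
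\]
where
\[
r_\delta(t,x):=\bE\int_0^t\cE\big((P_\delta-1)[G_{t-s}(x-\cdot)\sigma(u(s))]\big)\d s .
\]
Expanding $\cE$ in Fourier series shows that $r_\delta$ decreases to $0$ pointwise as $\delta\downarrow0$. It also shows that $r_\delta$ inherits the $L^2(\bP)$-continuity of the stochastic convolution. By Dini's theor, the convergence is uniform, and Gronwall's lemma gives $g_\delta\to0$. The same holds for $v$, so $v\le u$ by continuity. For the last assertion take $v=0$ and $\tilde b=b-b(0)$.
\end{proof}

\end{document}
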